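\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{hypothesis}[theorem]{\sc Hypothesis}
\newcommand{\cc}{\mathfrak c}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathcal R}

\title[Non-measurable subgroups]{On compact groups and their non-measurable subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} A Polish group is shown to be discrete if and only if all its subgroups have the Baire property. A locally compact group is shown to be discrete if and only if all its subgroups are Haar measurable. The main result is that every infinite compact group has a proper subgroup of full outer measure which is not meagre. This answers, in ZFC, the question raised by Saeki and Stromberg in 1985 and known as the Haar measure problem.
\end{abstract}
\maketitle

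\section{Introduction}

Let $G$ be a compact group. A subgroup of $G$ with the Baire property is either meagre or open, and a Haar measurable subgroup is either null or open. Arguments of this type have strong algebraic consequences. For instance, Shumyatsky used Baire category to show that if the commutators of a profinite group lie in a union of countably many nilpotent subgroups, then the commutator subgroup is finite-by-nilpotent \cite{sh}. One may ask whether the regularity assumptions in the two dichotomies are ever superfluous. Is there an infinite compact group all of whose subgroups are measurable, or all of whose subgroups have the Baire property?

We will show that there is no such group. All topological groups in this article are Hausdorff, subgroups are not assumed to be closed, and no axioms beyond ZFC are used. We write $\cc=2^{\aleph_0}$. The question about category is the easier one, and here compactness is not needed.

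\begin{theorem}\label{a} The following are equivalent for a Polish group $G$.
\begin{enumerate}
\item $G$ is not discrete;
\item Some subgroup of $G$ does not have the Baire property;
\item Some proper subgroup of $G$ meets every non-meagre subset of $G$ that has the Baire property.
\end{enumerate}
\end{theorem}

The question about measure has a longer history. Infinite compact abelian groups have non-measurable subgroups, see Hewitt and Ross \cite[(16.13)]{hr}. In 1985 Saeki and Stromberg asked whether the same holds for every infinite compact group \cite{ss}. Hern\'andez, Hofmann and Morris gave a positive answer for all compact groups except certain strongly complete metrizable profinite groups \cite{hhm}. Recall that a profinite group is strongly complete if its subgroups of finite index are open. In such a group the obvious source of non-measurable subgroups is missing.

The remaining case has been treated under additional set-theoretic assumptions. Brian and Mislove showed that the answer is positive if there is a non-null set of reals of cardinality less than $\cc$ \cite{bm}. Prze\'zdziecki, Szewczak and Tsaban obtained a positive answer from a weak consequence of the Continuum Hypothesis, and proved a corresponding conditional result for category \cite{pst}. As far as we know, the question has remained open in ZFC.

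Call a subgroup of a locally compact group \emph{thick} if it meets every compact set of positive Haar measure and every non-meagre set with the Baire property. A proper thick subgroup of a compact group is dense, has outer measure $1$ and inner measure $0$, and does not have the Baire property. The main result is as follows.

\begin{theorem}\label{mainth} The following are equivalent for a compact group $G$.
\begin{enumerate}
\item $G$ is infinite;
\item Some subgroup of $G$ is not Haar measurable;
\item $G$ has at least $2^{\cc}$ thick subgroups of index at least $\cc$.
\end{enumerate}
\end{theorem}

The proof does not rely on the partial results quoted above, and it also settles the locally compact case.

\begin{theorem}\label{b} The following are equivalent for a locally compact group $G$.
\begin{enumerate}
\item $G$ is not discrete;
\item Some subgroup of $G$ is not Haar measurable;
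\item $G$ has at least $2^{\cc}$ subgroups which are not Haar measurable and do not have the Baire property.
\end{enumerate}
\end{theorem}

Our argument resembles the device of \cite[Lemmas 3.1 and 3.2]{sh}. There one pulls a countable family of sets back along a word map, in which some arguments may be fixed, and uses the fact that small sets cannot cover a large one. As in \cite{pst}, we choose generators of the subgroup by transfinite induction and control the sections of the relevant relations by a Fubini argument. At a typical step one has to avoid fewer than $\cc$ small sets, but uncountably many of them. Neither Baire's theorem nor countable additivity applies, and this is where an extra axiom was needed.

Our substitute for Baire's theorem is Lemma \ref{cover}. In a finite quotient of order $q$, we arrange that every set to be avoided has density at most $q^{-\delta}$, with $\delta>0$ independent of $q$. A set of this kind is determined by boundedly many parameters from the same quotient, so only polynomially many of them occur. Consequently each contains only boundedly many points of a random sample. A theorem of Mycielski \cite{my} supplies a sample of cardinality $\cc$, and an ultrafilter ties the quotients together. Measuring sets by the exponent of $q$ along an ultrafilter is the idea behind Hrushovski's coarse pseudofinite dimension \cite{hru}, although we use no results of that theory.

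A group covered by countably many subgroups of infinite index must have a non-measurable subgroup if it is compact. Our argument does not decide whether every infinite compact group admits such a covering. Remark also that the subgroups in Theorem \ref{b} are only shown to be thick in an open subgroup of $G$.

\section{On subgroups without the Baire property}

We write $\langle X\rangle$ for the abstract subgroup generated by $X$. A non-principal ultrafilter $\U$ on the set of positive integers is fixed for the rest of the article. We say that a statement holds \emph{for most $n$} if the set of those $n$ for which it holds belongs to $\U$.

The first lemma refines the proof of Baire's theorem. It adapts the classical argument that a non-principal ultrafilter is not meagre (cf.\ \cite{ta}).

\begin{lemma}\label{baire} Let $T$ be a locally compact Hausdorff space or a complete metric space, and let $A_1,A_2,\dots$ be open subsets of $T$. Suppose that the set $D$ of points lying in all but finitely many of the $A_n$ is dense. Then
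\[S=\{y\in T\mid y\in A_n\text{ for most }n\}\]
meets every non-meagre subset of $T$ that has the Baire property.
\end{lemma}
\begin{proof} A non-meagre set with the Baire property contains a set of the form $O\cap\bigcap_{j\geq0}O_j$, where $O$ is non-empty and open and $O_0\supseteq O_1\supseteq\cdots$ are dense and open. We will choose non-empty open sets $W_j$, points $d_j\in W_j\cap D$ and integers $n_0<n_1<\cdots$ such that $d_j\in A_n$ for all $n\geq n_j$ and
\begin{equation}\label{nest}
\overline{W_{j+2}}\subseteq W_j\cap O_j\cap\bigcap_{n_j\leq n<n_{j+1}}A_n\qquad(j\geq0).
\end{equation}
Put $W_0=W_1=O$ and choose $d_0,d_1,n_0,n_1$ accordingly. Suppose that the choices with indices up to $j+1$ have been made. The open set $W_j\cap\bigcap_{n_j\leq n<n_{j+1}}A_n$ contains $d_j$, and so it meets $O_j$. Hence there is a non-empty open set $W_{j+2}$ satisfying (\ref{nest}). We take it to have compact closure in the locally compact case, and diameter less than $1/(j+1)$ in the metric case. Now choose $d_{j+2}\in W_{j+2}\cap D$ and a sufficiently large $n_{j+2}$.

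For $e=0,1$ there is a point $y_e\in\bigcap_{i\geq1}\overline{W_{e+2i}}$. By (\ref{nest}), it belongs to $O\cap\bigcap_jO_j$, and it belongs to $A_n$ for every $n$ in
\[I_e=\bigcup_{j\equiv e\ (\mathrm{mod}\ 2)}\{n\mid n_j\leq n<n_{j+1}\}.\]
Since $I_0\cup I_1$ is cofinite, one of $I_0,I_1$ belongs to $\U$. Thus one of $y_0,y_1$ lies in $S$.
\end{proof}

\begin{lemma}\label{proper} Let $H$ be a proper subgroup of a topological group $G$.
\begin{enumerate}
\item If $G$ is Polish or locally compact and $H$ meets every non-meagre set with the Baire property, then $H$ does not have the Baire property.
\item If $G$ is locally compact and $\sigma$-compact and $H$ meets every compact set of positive Haar measure, then $H$ is not measurable.
\end{enumerate}
\end{lemma}
\begin{proof} Choose $g\in G\setminus H$. In either case the coset $gH$ satisfies the same assumption as $H$. Note that $H$ misses $G\setminus H$, while $gH$ misses $H$. In case (1), if $H$ had the Baire property, then both $H$ and $G\setminus H$ would be meagre, contrary to Baire's theorem. In case (2), neither $H$ nor $G\setminus H$ contains a compact set of positive measure. If $H$ were measurable, both would be null by inner regularity, which is impossible.
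\end{proof}

\begin{proof}[Proof of Theorem \ref{a}] Clearly (2) implies (1), and (3) implies (2) by Lemma \ref{proper}. Suppose that $G$ is not discrete. Then $G$ is uncountable by Baire's theorem. Let $\Gamma=\{d_1,d_2,\dots\}$ be a countable dense subgroup and choose $g\in G\setminus\Gamma$.

For each $n$ there are finitely many products of at most $n$ factors taken from $d_1^{\pm1},\dots,d_n^{\pm1}$, and none of them equals $g$. By continuity there is an open set $A_n$ containing $d_1,\dots,d_n$ such that $g$ is not a product of at most $n$ elements of $A_n\cup A_n^{-1}$. Lemma \ref{baire} applies to these sets. Let $S$ be as in that lemma. Any finitely many elements of $S$ lie together in $A_n$ for arbitrarily large $n$. Therefore $g\notin\langle S\rangle$, and the subgroup $\langle S\rangle$ satisfies (3).
\end{proof}

\section{On subgroups that are not Haar measurable}

The proofs of Theorems \ref{mainth} and \ref{b} will be reduced to profinite groups and Lie groups. The next hypothesis allows us to handle the two cases together. By a word in $m$ variables with coefficients in a group $L$ we mean an element of the free product of $L$ and the free group of rank $m$. It defines a map $L^m\to L$.

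\begin{hypothesis}\label{aaa} Let $L$ be a second countable locally compact group and $\Omega$ a compact subset of $L$ with non-empty interior $\Omega^\circ$. Let $\nu$ be a Borel probability measure on $\Omega$ with the same null sets as the restriction of Haar measure. For $n\geq1$ let $\pi_n\colon\Omega\to Q_n$ be a Borel map onto a finite set of cardinality $q_n\geq2^n$, whose fibres we call $n$-cells. Assume that
\begin{enumerate}
\item Every $n$-cell has $\nu$-measure $1/q_n$;
\item There is a sequence $d_1,d_2,\dots$, dense in $\Omega^\circ$, such that for all $i$ and $n$ the $n$-cell containing $d_i$ is a neighbourhood of $d_i$ in $L$;
\item For every word $w$ in $m$ variables with coefficients in $L$ there is a constant $c$ such that, for all $n$ and all $n$-cells $C_1,\dots,C_m$, the set $w(C_1,\dots,C_m)$ meets at most $c$ of the $n$-cells.
\end{enumerate}
\end{hypothesis}

\begin{lemma}\label{cells} Let $L$ be a second countable group which is either an infinite profinite group or a Lie group of positive dimension. Then $\Omega$, $\nu$ and $\pi_n$ can be chosen so that Hypothesis \ref{aaa} holds.
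\end{lemma}
\begin{proof} Suppose that $L$ is profinite. Take $\Omega=L$, let $\nu$ be the normalized Haar measure, and let $\pi_n$ be the projection onto the quotient by an open normal subgroup of index at least $2^n$. Conditions (1) and (2) are clear, and (3) holds with $c=1$.

Suppose that $L$ is a Lie group of dimension $d\geq1$. Let $\varphi$ be a diffeomorphism from an open subset of $L$ onto $\mathbb R^d$. Put $\Omega=\varphi^{-1}([0,1]^d)$ and let $\nu$ correspond to Lebesgue measure. Haar measure has a continuous positive density in this chart, so the null sets agree. Partition $[0,1]$ into $2^n$ intervals of length $2^{-n}$, and take as $n$-cells the preimages of the resulting $2^{nd}$ cubes. Then (1) holds. For (2) we use points of $\Omega^\circ$ none of whose coordinates is a dyadic rational.

To check (3), choose a smooth map $\psi\colon L\to\mathbb R^d$ which agrees with $\varphi$ on $\Omega$. The map
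\[(t_1,\dots,t_m)\mapsto\psi\bigl(w(\varphi^{-1}(t_1),\dots,\varphi^{-1}(t_m))\bigr)\]
is smooth on $\mathbb R^{dm}$. Hence it is Lipschitz on $[0,1]^{dm}$, say with constant $\lambda$ for the maximum norms. It follows that $\varphi(w(C_1,\dots,C_m)\cap\Omega)$ has diameter at most $\lambda2^{-n}$, and so it meets at most $(\lambda+2)^d$ of the cubes.
\end{proof}

Assume Hypothesis \ref{aaa}. A \emph{thin relation} of arity $m\geq0$ is a sequence $R=(R_n)_{n\geq1}$ of subsets $R_n\subseteq Q_n^m$ such that, for some $\varepsilon>0$,
\[|R_n|\leq q_n^{m-\varepsilon}\quad\text{for all sufficiently large }n.\]
We fix one such number $\varepsilon=\varepsilon(R)$ for each thin relation. A tuple $h\in\Omega^m$ \emph{satisfies} $R$ if $\pi_n(h)\in R_n$ for most $n$, where $\pi_n$ is applied to each coordinate. If $m=0$, then $R_n$ is empty for all large $n$. Thus the empty tuple satisfies no thin relation.

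Let $R$ be a thin relation of arity $m+1$ and let $\varepsilon=\varepsilon(R)$. For $a\in Q_n^m$ put $R_n(a)=\{b\in Q_n\mid(a,b)\in R_n\}$, and define
\[R'_n=\{a\in Q_n^m\mid |R_n(a)|>q_n^{1-\varepsilon/2}\}.\]
For large $n$ we have $|R_n'|\,q_n^{1-\varepsilon/2}\leq|R_n|\leq q_n^{m+1-\varepsilon}$, whence $|R'_n|\leq q_n^{m-\varepsilon/2}$. So $R'=(R'_n)$ is a thin relation of arity $m$.

We will need the following theorem of Mycielski \cite{my}. If $E_i\subseteq[0,1]^{k_i}$, for $i=1,2,\dots$, are sets of Lebesgue measure zero, then there is a non-empty perfect set $P\subseteq[0,1]$ such that no $k_i$-tuple of pairwise distinct elements of $P$ belongs to $E_i$, for any $i$. In particular $|P|=\cc$. A compact metrizable space with a non-atomic Borel probability measure is Borel isomorphic to $[0,1]$ by a measure-preserving map \cite[Theorem 17.41]{ke}. Hence a subset of cardinality $\cc$ with the same property exists in any such space.

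\begin{lemma}\label{cover} Assume Hypothesis \ref{aaa}. Let $\R$ be a countable set of thin relations and let $K\subseteq\Omega$ be a compact set with $\nu(K)>0$. Then $K$ has a subset $P$ of cardinality $\cc$ with the following property. If $R\in\R$ has arity $m+1$ and $h\in\Omega^m$ does not satisfy $R'$, then $(h,x)$ satisfies $R$ for only finitely many $x\in P$.
\end{lemma}
\begin{proof} Let $R\in\R$ have arity $m+1$ and put $\varepsilon=\varepsilon(R)$. Choose an integer $k=k(R)$ with $k\varepsilon/2\geq m+1$, and set
\[E_n(R)=\bigcup_{a\in Q_n^m\setminus R'_n}\bigl(\pi_n^{-1}(R_n(a))\bigr)^k\subseteq\Omega^k.\]
There are at most $q_n^m$ terms in this union. For $a\notin R_n'$ the set $\pi_n^{-1}(R_n(a))$ has measure at most $q_n^{-\varepsilon/2}$. Therefore
\[\nu^k(E_n(R))\leq q_n^{m-k\varepsilon/2}\leq q_n^{-1}\leq2^{-n}.\]
By the Borel--Cantelli lemma, the set $E(R)$ of tuples lying in $E_n(R)$ for infinitely many $n$ is null.

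The measure $\nu$ has no atoms, by condition (1) of the hypothesis. We apply Mycielski's theorem to $K$, with the normalized restriction of $\nu$, and to the countably many null sets $E(R)\cap K^{k(R)}$. This gives $P\subseteq K$ of cardinality $\cc$ such that no tuple of pairwise distinct elements of $P$ belongs to any $E(R)$.

Suppose that $h\in\Omega^m$ does not satisfy $R'$. Since $\U$ is an ultrafilter, $\pi_n(h)\notin R'_n$ for most $n$. Assume that $y_1,\dots,y_k$ are distinct elements of $P$ such that each $(h,y_j)$ satisfies $R$. Then for most $n$ we have simultaneously $\pi_n(h)\notin R'_n$ and $\pi_n(y_j)\in R_n(\pi_n(h))$ for $j=1,\dots,k$. For all these $n$ the tuple $(y_1,\dots,y_k)$ lies in $E_n(R)$. Hence it lies in $E(R)$, a contradiction. Thus fewer than $k$ elements $x\in P$ are such that $(h,x)$ satisfies $R$.
\end{proof}

\begin{lemma}\label{free} Assume Hypothesis \ref{aaa} and let $\R$ be a countable set of thin relations. Then $\Omega$ has a subset $X$, which is a disjoint union $X_0\cup X_1$, such that
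\begin{enumerate}
\item $X_0$ meets every compact subset of $\Omega$ of positive measure;
\item $X_1$ has cardinality $\cc$;
\item No tuple of pairwise distinct elements of $X$ satisfies a member of $\R$.
\end{enumerate}
\end{lemma}
\begin{proof} Enlarging $\R$, we can assume that it is closed under permutations of coordinates and under the operation $R\mapsto R'$. It is still countable. As $\Omega$ is second countable, it has at most $\cc$ compact subsets. List those of positive measure as $K_\alpha$, for ordinals $\alpha<\cc$, in such a way that each of them occurs $\cc$ times.

By transfinite induction we choose distinct elements $x_\alpha\in K_\alpha$ so that
\begin{equation}\label{inv}
(x_{\alpha_1},\dots,x_{\alpha_m})\text{ satisfies no member of }\R\text{ if }\alpha_1<\dots<\alpha_m.
\end{equation}
This is true of the empty tuple. Suppose that $x_\beta$ has been chosen for every $\beta<\alpha$, and that (\ref{inv}) holds for all tuples with indices below $\alpha$. Let $P\subseteq K_\alpha$ be given by Lemma \ref{cover}.

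Consider a pair $(R,h)$, where $R\in\R$ has arity $m+1$ for some $m\geq0$ and $h=(x_{\alpha_1},\dots,x_{\alpha_m})$ with $\alpha_1<\dots<\alpha_m<\alpha$. Since $R'\in\R$, the tuple $h$ does not satisfy $R'$. So $(h,x)$ satisfies $R$ for only finitely many $x\in P$. We discard these elements for all pairs $(R,h)$, and we also discard the elements $x_\beta$ with $\beta<\alpha$. At most $\max(\aleph_0,|\alpha|)$ elements are discarded, and this cardinal is less than $\cc$. Let $x_\alpha$ be any remaining element of $P$. Then (\ref{inv}) is preserved.

Put $X=\{x_\alpha\mid\alpha<\cc\}$. Since $\R$ is closed under permutations of coordinates, (\ref{inv}) gives (3). Let $X_0$ consist of those $x_\alpha$ for which $K_\alpha$ occurs in the list for the first time, and let $X_1=X\setminus X_0$. Then (1) and (2) hold as well.
\end{proof}

\begin{lemma}\label{thick} Assume Hypothesis \ref{aaa}. Let $G$ be a locally compact group with a compact normal subgroup $N$ such that $G/N=L$. Then $G$ has at least $2^\cc$ thick subgroups of index at least $\cc$.
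\end{lemma}
\begin{proof} Let $\Gamma$ be a countable dense subgroup of $L$. The translates $\gamma\Omega^\circ$, where $\gamma\in\Gamma$, cover $L$. Let $d_1,d_2,\dots$ be as in the hypothesis, and let $A_n\subseteq\Omega^\circ$ be the union of the interiors of the $n$-cells containing $d_1,\dots,d_n$. Thus $A_n$ is open, it meets at most $n$ of the $n$-cells, and $d_i\in A_n$ whenever $n\geq i$. Put
\[S=\{y\in\Omega^\circ\mid y\in A_n\text{ for most }n\}.\]

Let $m,l\geq0$ and let $w$ be a word in $m+l$ variables with coefficients in $\Gamma$. Define $R_n\subseteq Q_n^{m+1}$ to be the set of tuples $(\pi_n(x_1),\dots,\pi_n(x_{m+1}))$, where $x_1,\dots,x_{m+1}\in\Omega$ and
\begin{equation}\label{word}
x_{m+1}=w(x_1,\dots,x_m,y_1,\dots,y_l)
\end{equation}
for some $y_1,\dots,y_l\in A_n$. There are $q_n^m$ choices for the cells of $x_1,\dots,x_m$ and at most $n^l$ choices for those of $y_1,\dots,y_l$. By condition (3) of the hypothesis, $|R_n|\leq c\,n^lq_n^m$ for a constant $c$. Since $q_n\geq2^n$, this is at most $q_n^{m+1/2}$ for large $n$. Hence $R=(R_n)$ is a thin relation of arity $m+1$.

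Let $\R$ be the countable set of relations obtained in this way, and let $X=X_0\cup X_1$ be given by Lemma \ref{free}. We claim that
\begin{equation}\label{irr}
x\notin\langle\Gamma\cup S\cup(X\setminus\{x\})\rangle\quad\text{for every }x\in X.
\end{equation}
Otherwise an equation of the form (\ref{word}) holds with pairwise distinct $x_1,\dots,x_{m+1}\in X$ and with $y_1,\dots,y_l\in S$. For most $n$ all the $y_j$ lie in $A_n$. So $(x_1,\dots,x_{m+1})$ satisfies the corresponding member of $\R$, contrary to the choice of $X$. This proves (\ref{irr}).

Let $f\colon G\to L$ be the projection and put $H=f^{-1}(\langle\Gamma\cup S\cup X_0\rangle)$. We will show that $H$ is thick. First let $K\subseteq G$ be a compact set of positive measure. Since $N$ is compact, the image under $f$ of a Haar measure on $G$ is a Haar measure on $L$. Hence the compact set $f(K)$ has positive measure. For some $\gamma\in\Gamma$ the compact set $\gamma^{-1}f(K)\cap\Omega$ has positive measure, and so it contains an element $x\in X_0$. Then $\gamma x\in f(K)$, which shows that $H$ meets $K$.

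Next let $B\subseteq G$ be a non-meagre set with the Baire property, and let $T=f^{-1}(\Omega^\circ)$. Countably many translates $tT$ with $t\in f^{-1}(\Gamma)$ cover $G$. For one of these elements $t$, the set $t^{-1}B\cap T$ is non-meagre and has the Baire property in the locally compact space $T$. Because $f$ is open, the preimage of $\{d_1,d_2,\dots\}$ is dense in $T$. Thus Lemma \ref{baire} applies to the open sets $f^{-1}(A_n)$, and shows that $f^{-1}(S)$ meets $t^{-1}B$. Since $t\in H$ and $f^{-1}(S)\subseteq H$, the subgroup $H$ meets $B$. So $H$ is thick.

There are $2^\cc$ subsets $Y\subseteq X_1$ with $|X_1\setminus Y|=\cc$. For each of them put
\[L_Y=\langle\Gamma\cup S\cup X_0\cup Y\rangle.\]
By (\ref{irr}) we have $L_Y\cap X_1=Y$, and distinct elements of $X_1\setminus Y$ lie in distinct cosets of $L_Y$. Therefore the subgroups $f^{-1}(L_Y)$ are pairwise distinct and have index at least $\cc$. All of them contain $H$, and hence are thick.
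\end{proof}

It remains to find suitable quotients.

\begin{proof}[Proof of Theorem \ref{mainth}] A finite group is discrete, so (2) implies (1). By Lemma \ref{proper}, (3) implies (2). Suppose that $G$ is infinite. By the Peter--Weyl theorem, $G$ is an inverse limit of compact Lie groups which are quotients of $G$. If one of these has positive dimension, denote it by $L$. Otherwise $G$ is profinite. In that case choose open normal subgroups $N_1>N_2>\cdots$ and put $L=G/\bigcap_nN_n$. This is an infinite second countable profinite group. In both cases Lemmas \ref{cells} and \ref{thick} give (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{b}] We only need to show that (1) implies (3). By the Gleason--Yamabe theorem (see \cite{tao}), $G$ has an open subgroup $G_0$ with a compact normal subgroup $N$ such that $G_0/N$ is a Lie group. Replacing $G_0$ by the preimage of the identity component, we can assume that $G_0/N$ is connected. Then $G_0/N$ is second countable and $G_0$ is $\sigma$-compact.

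If $G_0/N$ has positive dimension, then $G_0$ has at least $2^\cc$ proper thick subgroups by Lemmas \ref{cells} and \ref{thick}. Otherwise $G_0=N$ is compact. It is infinite because $G$ is not discrete, and the same conclusion follows from Theorem \ref{mainth}. By Lemma \ref{proper}, these subgroups are not measurable in $G_0$ and do not have the Baire property in $G_0$. Since $G_0$ is open, the same is true in $G$.
\end{proof}

\end{document}
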